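\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Eg}[Thm]{Example}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Hyp}[Thm]{Hypothesis}
\newtheorem{Rmk}[Thm]{Remark}

\numberwithin{equation}{Thm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ns}{\mathrm{ns}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Trace}{Trace}


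\begin{document}
\title{Fields of norms for curves and the perfectoid Lubin--Tate space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ivanov and Weinstein showed that a geometric component of the infinite-level
Lubin--Tate curve is cohomologically smooth away from its CM points. We show
that this locus is smooth in a much stronger sense: its tilt is the completed
perfection of a smooth rigid analytic curve, which is unique up to Frobenius
and carries an action of $\SL_2$. In particular, each of its classical points
has a neighborhood isomorphic to the perfectoid disc. More generally, an
infinite $p$-adic Lie tower over a smooth affinoid curve tilts to the
perfection of a smooth affinoid curve if and only if its Betti numbers are
bounded. The proof extends the field of norms construction to such towers,
with no restriction on the Lie group.
\end{abstract}

\maketitle

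\section*{Introduction}

This paper concerns the local shape of the perfectoid spaces which arise as
limits of towers of $p$-adic curves. To put the question in context, we begin
with the case of a point. Let $K$ be a finite extension of $\QQ_p$, and let
$K_\infty/K$ be a totally ramified Galois extension whose group $G$ is an
infinite $p$-adic Lie group. By the work of Sen \cite{Sen72} and
Fontaine--Wintenberger \cite{Win83}, the completion of $K_\infty$ is a
perfectoid field, and its tilt is the completed perfection of a Laurent series
field, the \emph{field of norms}. However complicated $G$ may be, the top of
the tower is thus described by a noetherian object in characteristic $p$ on
which $G$ acts.

Now replace $K$ by a smooth rigid analytic curve over a complete algebraically
closed extension $C$ of $\QQ_p$. The central example is the Lubin--Tate tower
of height $2$, which describes the supersingular locus of the tower of modular
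curves. A geometric component $M$ of its limit is a perfectoid space
\cite{SW13, Wei16}, and it is a torsor over the open unit disc under
$\SL_2(\ZZ_p)$. There are two senses in which an open subset of $M$ might be
called smooth:
\begin{itemize}
\item it might be \emph{cohomologically smooth} \cite{Sch17}, meaning roughly
that it satisfies Poincar\'e duality with coefficients prime to $p$;
\item it might be locally \'etale over the perfectoid disc
$\Spa C\langle T^{1/p^\infty}\rangle$.
\end{itemize}
The second property implies the first. Using the Jacobian criterion of
Fargues--Scholze \cite{FS21}, Ivanov and Weinstein \cite{IW20} proved that the
complement $M^{\ns}$ of the CM points has the first property. The Jacobian
criterion produces no coordinates, and it leaves open whether $M^{\ns}$ has
the second. One cannot simply apply the implicit function theorem, since the
equation defining $M$ involves $p$-power roots of unbounded order.

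We show that $M^{\ns}$ does have the second property. Our principal result
(Theorem~\ref{main theorem}) applies to any torsor under an infinite compact
$p$-adic Lie group over a smooth affinoid curve. It states that such a torsor
is cohomologically smooth if and only if its cohomology is finite, and that in
this case it is a perfectoid space whose tilt is the completed perfection of a
smooth affinoid curve. The coordinate ring of that curve is an inverse limit
of rings of functions at finite level, taken along a power of Frobenius. Two
facts make this limit well behaved. One is a uniform lower bound on
ramification at the boundary of the affinoid (Theorem~\ref{Sen theorem}),
analogous to Sen's theorem; it allows us to define the transition maps. The
other is the stabilization of the genus, which makes them surjective.

We also show that the resulting curve is unique up to Frobenius
(Theorem~\ref{uniqueness}). This extends to curves a theorem of Kedlaya
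\cite{Ked18} on automorphisms of perfect power series rings, and it allows us
to glue. In Section~\ref{sec:Lubin-Tate} we conclude that the tilt of the
whole of $M^{\ns}$ is the perfection of a single smooth rigid analytic curve
with an action of $\SL_2(\QQ_p)$ (Theorem~\ref{Lubin-Tate theorem}). The same
holds with $\QQ_p$ replaced by any finite extension.

Relative versions of the field of norms have been constructed before.
Andreatta \cite{And06} treats towers obtained by extracting $p$-power roots of
toric coordinates, together with their finite covers, and Scholl \cite{Scl06}
treats deeply ramified towers of fields with imperfect residue field. Our
inverse limit is of the same form as theirs and as Wintenberger's. The
difference is that we are given no coordinates and no hypothesis on
ramification, and the group may be nonabelian and of any dimension. On the
other hand, our method is confined to curves; we do not settle the
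corresponding question for Rapoport--Zink spaces of higher dimension.

\section{Background on curves and towers}

\begin{Hyp}
Throughout the paper, fix distinct primes $p$ and $\ell$ and a complete
algebraically closed extension $C$ of $\QQ_p$. Let $v$ be its valuation,
normalized by $v(p)=1$, and let $C^\flat$ be its tilt. We regard rigid
analytic spaces as adic spaces and write $\Spa A$ for $\Spa(A,A^\circ)$. A
\emph{curve} is a separated rigid analytic space of pure dimension $1$. We use
the tilting equivalence of \cite{Sch12} freely.
\end{Hyp}

\begin{Def}
For a curve $Y$ over $C^\flat$, let $Y^{\perf}$ denote its completed
perfection. This is a perfectoid space with the same underlying topological
space as $Y$. A \emph{deperfection} of a perfectoid space $Z$ over $C^\flat$
is a subsheaf $\cE\subset\cO_Z$ which is the structure sheaf of a smooth curve
$Y$ with $Y^{\perf}=Z$. If $\cE$ is a deperfection, then so is $\cE^{p^m}$ for
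every $m\in\ZZ$.
\end{Def}

\begin{Def}
A \emph{Lie tower} over a smooth curve $X$ over $C$ is a pro-\'etale torsor
$\widetilde X\to X$ under an infinite compact $p$-adic Lie group $G$. We view
$\widetilde X$ as the diamond $\varprojlim_H \widetilde X/H$, where $H$ runs
over the open subgroups of $G$.

The group $G$ has an open normal subgroup which is a uniform pro-$p$ group
\cite{DDMS99}. When $G$ itself is uniform of dimension $d$, we write
$\fg\cong\ZZ_p^d$ for its Lie lattice, and we put
$G_n:=G^{p^n}=\exp(p^n\fg)$ and $X_n:=\widetilde X/G_n$. Each $G_n$ is
uniform, $G_n/G_{n+1}$ has order $p^d$, and $x\mapsto\exp(p^nx)$ induces an
isomorphism of groups
\begin{equation}\label{abelian layers}
\fg/p^n\fg\cong G_n/G_{2n}.
\end{equation}
We have $H^i(\widetilde X,\FF_\ell)=\varinjlim_n H^i(X_n,\FF_\ell)$ if $X$ is
affinoid, and the transition maps are injective because $G$ is pro-$p$. If
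every $X_n$ is connected, then so is $\widetilde X$.
\end{Def}

\begin{Def}
Let $W=\Spa A$ be a smooth connected affinoid curve over $C$. By the theorem
of Grauert--Remmert \cite[\S 6.4.3]{BGR84}, $A^\circ$ is topologically of
finite type over $\cO_C$. The \emph{canonical reduction}
$\overline W:=\Spec\overline A$, where
$\overline A:=A^\circ/A^{\circ\circ}$, is a reduced connected affine curve.
Its irreducible components correspond to the \emph{Shilov points} of $W$, and
the spectral norm on $A$ is the maximum of the norms at these points. Complete
$\overline W$ to a projective curve by adding smooth points, called the
\emph{points at infinity}. Let $s(W)$ be the number of these points, and let
$g(W)$ be the arithmetic genus of the completed curve.
\end{Def}

\begin{Lem}\label{Betti number}
We have $\dim H^1(W,\FF_\ell)=2g(W)+s(W)-1$.
\end{Lem}
\begin{proof}
By \cite{FM86}, the completion of $\overline W$ is the reduction of a smooth
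projective curve containing $W$ as the preimage of $\overline W$. This curve
has genus $g(W)$, and the complement of $W$ in it consists of $s(W)\geq1$ open
discs. The formula follows.
\end{proof}

We need only two facts about cohomological smoothness, by which we always mean
$\ell$-cohomological smoothness over the base field. The first follows from
\cite[Proposition~23.12]{Sch17} and duality. The second follows from
\cite[Proposition~24.4]{Sch17}, since a curve and its perfection define the
same diamond.

\begin{Thm}[Scholze]\label{smoothness facts}
\begin{enumerate}
\item[(a)] A separated spatial diamond which is cohomologically smooth has
finite cohomology groups with coefficients in $\FF_\ell$.
\item[(b)] A perfectoid space over $C$ whose tilt admits a deperfection is
cohomologically smooth.
\end{enumerate}
\end{Thm}

\section{Fierce extensions}
\label{sec:fierce}

We next study extensions of the field attached to a Shilov point. The
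estimates in this section go back to Hyodo \cite{Hyo87} in the discretely
valued case, and the use of differential forms to compute the different
follows \cite{CTT16}. We include proofs, which are short in our setting.

\begin{Def}
A \emph{field of type $2$} is the completed residue field $L$ of a curve over
$C$ at a point of type $2$, such as a Shilov point. It has the same value
group as $C$, and its residue field $\overline L$ is a function field in one
variable over that of $C$. Any finite extension $L'/L$ is again of type $2$,
and $[L':L]=[\overline{L'}:\overline L]$ by the stability theorem
\cite[Corollary~6.3.4]{Tem10}.

If $z\in\cO_L$ and $\overline z\notin\overline L^p$, then the module of
continuous differentials of $\cO_L$ over $\cO_C$ is free on $dz$
\cite[\S2]{CTT16}. We put $\Omega_L:=L\,dz$ and $v_L(f\,dz):=v(f)$; this does
not depend on the choice of $z$. For $u\in\cO_L^\times$ we have
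$v_L(\dlog u)\geq0$.
\end{Def}

\begin{Def}
A finite Galois extension $L'/L$ of fields of type $2$ is \emph{fierce} if its
residue extension is purely inseparable. If its degree is $N$, then
$\overline{L'}=\overline L^{1/N}$. For any $y\in\cO_{L'}$ whose residue is not
a $p$-th power, $1,y,\dots,y^{N-1}$ is then an orthonormal basis of $L'$ over
$L$, so $\cO_{L'}=\cO_L[y]$. For $g\in\Gal(L'/L)$, put
\[
i_{L'}(g):=\min_{x\in\cO_{L'}}v(gx-x)=v(gy-y)>0,
\qquad
\delta(L'/L):=\sum_{g\neq1}i_{L'}(g).
\]
\end{Def}

\begin{Lem}\label{different}
Let $L'/L$ be a fierce extension, and put $\delta:=\delta(L'/L)$.
\begin{enumerate}
\item[(a)] For $\omega\in\Omega_L$, we have
$v_{L'}(\omega)=v_L(\omega)+\delta$. In particular, $\delta$ is additive in
towers.
\item[(b)] For $x\in L'$, we have $v(\Trace_{L'/L}x)\geq v(x)+\delta$.
\item[(c)] If $L''$ is the fixed field of a normal subgroup $H$ and
$g\notin H$, then $i_{L''}(g)=\sum_{h\in H}i_{L'}(gh)$.
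\end{enumerate}
\end{Lem}
\begin{proof}
Let $f(T)=T^N-\sum_{j<N}a_jT^j$ be the minimal polynomial of $y$, so that
$\delta=v(f'(y))$. We have $\overline{a_0}\notin\overline L^p$ and $v(a_j)>0$
for $j>0$. Hence $f'(y)\,dy=\sum_jy^j\,da_j$ is a unit multiple of $da_0$,
which gives (a). Part (b) holds because the trace carries
$f'(y)^{-1}\cO_{L'}$ into $\cO_L$. Part (c) is
\cite[Chapter~IV, Proposition~3]{Ser79}, whose proof uses only that the rings
of integers are monogenic.
\end{proof}

\begin{Def}
Let $L'/L$ be a cyclic fierce extension of degree $p^k$, with intermediate
fields $L=K_0\subset\dots\subset K_k=L'$. The \emph{steps} of $L'/L$ are the
positive real numbers $e_j:=\delta(K_j/K_{j-1})$ for $j=1,\dots,k$. The steps
of a character are those of the cyclic extension which it defines.
\end{Def}

\begin{Lem}\label{degree p}
Let $L'=L(t)$ be a fierce extension of degree $p$ with
$t^p=u\in\cO_L^\times$, and put $e:=\delta(L'/L)$.
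\begin{enumerate}
\item[(a)] We have $e\leq1$, and we can write $t=w(1+ay)$ with
$w\in\cO_L^\times$, $a\in C$, $y\in\cO_{L'}$, where
$v(a)=\frac{1-e}{p-1}$ and $\overline y$ is not a $p$-th power.
\item[(b)] We have $e>1/p$ if and only if $v_L(\dlog u)<1$.
\end{enumerate}
\end{Lem}
\begin{proof}
If $\overline t\notin\overline L$, take $w=a=1$. Otherwise, expand $t$ in an
orthonormal power basis, let $w$ be the constant coefficient, and choose
$a\in C$ with $v(a)=v(t/w-1)$. In both cases $t=w(1+ay)$ with $v(a)\geq0$ and
$\overline y\notin\overline L=\overline{L'}^p$. For a generator $g$ of the
Galois group, $gt/t$ is a primitive $p$-th root of unity, so
\[
\frac1{p-1}=v(gt-t)=v(a)+i_{L'}(g)=v(a)+\frac e{p-1}.
\]
This proves (a). For (b), write $\dlog u=p\dlog w+\omega$ with
$\omega=p\dlog(1+ay)\in\Omega_L$. We have $v_L(p\dlog w)\geq1$, while by
Lemma~\ref{different}(a),
\[
v_L(\omega)=1+v(a)-e=\frac p{p-1}(1-e).
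\]
The last quantity is less than $1$ exactly when $e>1/p$.
\end{proof}

\begin{Lem}\label{Hyodo}
Let $e_1,e_2$ be the steps of a cyclic fierce extension of degree $p^2$. Then
$e_2>1/p$ or $e_2\geq\frac32e_1$. In particular, if $e_1>1/p$, then
$e_2>1/p$.
\end{Lem}
\begin{proof}
Let $K_0\subset K_1\subset K_2$ be the fields, and let $g$ generate
$\Gal(K_2/K_0)$. Choose $t\in\cO_{K_2}^\times$ such that $gt=\zeta t$ for a
primitive $p^2$-th root of unity $\zeta$. Apply Lemma~\ref{degree p}(a) to
$K_2/K_1$ to write $t=w(1+ay)$, and define $b$ by
\[
1+b=\frac{1+a\,g(y)}{1+ay}=\frac{\zeta w}{g(w)}.
\]
The second expression shows that $b\in K_1$ and
$\Norm_{K_1/K_0}(1+b)=\zeta^p$. All generators of $\Gal(K_2/K_0)$ have the
same value of $i_{K_2}$, so Lemma~\ref{different}(c) gives
$p\,i_{K_2}(g)=e_1/(p-1)$. The first expression therefore shows that
\[
v(b)=v(a)+i_{K_2}(g)=\frac{1-e_2+e_1/p}{p-1}.
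\]
Expanding the norm, we have $\zeta^p-1=\Norm(b)+\Trace(b')$ for some
$b'\in K_1$ with $v(b')\geq v(b)$. By Lemma~\ref{different}(b),
\[
\frac1{p-1}\geq\min\{p\,v(b),\ v(b)+e_1\}.
\]
If the first term realizes the minimum, then $e_2\geq1-1/p+e_1/p>1/p$. If the
second does, then $e_2\geq(p-1+1/p)e_1\geq\frac32e_1$.
\end{proof}

\begin{Cor}\label{cyclic estimates}
Let $L(u^{1/p^k})/L$ be a fierce extension of degree $p^k$, with
$u\in\cO_L^\times$ and with steps $e_1,\dots,e_k$. Put
$\kappa:=v_L(\dlog u)$.
\begin{enumerate}
\item[(a)] If $\kappa\geq k$, then $(3/2)^{k-1}e_1\leq e_k\leq1/p$.
\item[(b)] If $\kappa\leq(k-1)/2$, then $e_k>1/p$.
\end{enumerate}
\end{Cor}
\begin{proof}
By Lemmas~\ref{different}(a) and \ref{degree p}(b), for $0\leq j<k$ we have
$e_{j+1}>1/p$ if and only if
\[
\kappa-j+e_1+\dots+e_j<1.
\]
In case (a) this never holds, and we conclude by Lemma~\ref{Hyodo}. In case
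(b), suppose that $e_k\leq1/p$. By Lemma~\ref{Hyodo}, every step is then at
most $1/p\leq1/2$. The displayed inequality thus holds for $j=k-1$, a
contradiction.
\end{proof}

\begin{Lem}\label{conductor}
Let $L'/L$ be a nontrivial abelian fierce extension. Then its Galois group has
a nontrivial character whose steps $e_1,\dots,e_k$ satisfy
\[
\delta(L'/L)\leq e_1+\dots+e_k+\frac{e_k}{p-1}.
\]
\end{Lem}
\begin{proof}
For a complex character $\chi$, put
$\sigma(\chi):=\sum_{g\neq1}i_{L'}(g)(1-\chi(g))$. The average of
$\sigma(\chi)$ over all $\chi$ is $\delta(L'/L)$, and $\sigma(1)=0$. By
Lemma~\ref{different}(c), we may compute $\sigma(\chi)$ in the cyclic
extension defined by $\chi$, where $i(g)$ depends only on the order of $g$.
The sum of $\chi(g)$ over the elements of order $p^j$ is $-1$ for $j=1$ and
$0$ for $j>1$. Hence $\sigma(\chi)=e_1+\dots+e_k+e_k/(p-1)$.
\end{proof}

\section{Ramification in Lie towers}
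\label{sec:Sen}

\begin{Hyp}
Throughout \S\ref{sec:Sen}, let $L_0$ be a field of type $2$, and let
$L_\infty/L_0$ be a Galois extension whose group $G$ is uniform of dimension
$d\geq1$. Let $L_n$ be the fixed field of $G_n$, and assume that each
$L_n/L_0$ is fierce. Put $\delta_n:=\delta(L_n/L_0)$.
\end{Hyp}

The aim of this section is the following analogue of a theorem of Sen
\cite{Sen72}.

\begin{Thm}\label{Sen theorem}
There exists $c>0$ such that for all sufficiently large $n$, we have
$v(gx-x)\geq c$ for all $g\in G_n$ and $x\in\cO_{L_{n+1}}$.
\end{Thm}

Like Sen, we exploit the long abelian layers \eqref{abelian layers}. We
compare different layers by means of a single differential form, modelled on
the geometric Sen operator of Pan \cite{Pan22}. We construct it directly, and
need no comparison with that operator.

\begin{Def}
Let $\widehat L_\infty$ be the completion of $L_\infty$. Put
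$\Omega:=\widehat L_\infty\otimes_{L_0}\Omega_{L_0}$, and extend $v_{L_0}$ to
a valuation $v_0$ on $\Omega$. By Lemma~\ref{different}(a), we have
$v_{L_n}=v_0+\delta_n$ on $\Omega_{L_n}\subset\Omega$.

Fix a compatible system of primitive $p^n$-th roots of unity $\zeta_n$, and
put $\fg^*:=\Hom(\fg,\ZZ_p)$. By \eqref{abelian layers}, each
$\lambda\in\fg^*$ defines a character $\chi_{n,\lambda}$ of $G_n/G_{2n}$
taking $\exp(p^nx)$ to $\zeta_n^{\lambda(x)}$. By Kummer theory, we may choose
an eigenvector $t_{n,\lambda}\in\cO_{L_{2n}}^\times$ for this character. Put
\[
u_{n,\lambda}:=t_{n,\lambda}^{p^n}\in\cO_{L_n}^\times,
\qquad
\kappa_n(\lambda):=v_{L_n}(\dlog u_{n,\lambda})\geq0.
\]
We call $\lambda$ \emph{primitive} if $\lambda\notin p\fg^*$. For
$1\leq k\leq n$, the cyclic subextensions of $L_{n+k}/L_n$ of degree $p^k$ are
precisely the fields $L_n(u_{n,\lambda}^{1/p^k})$ with $\lambda$ primitive.
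\end{Def}

\begin{Lem}\label{Sen form}
There is a $G$-equivariant $\ZZ_p$-linear map $\Theta:\fg^*\to\Omega$, given
by $\Theta(\lambda)=\lim_np^n\dlog u_{n,\lambda}$. For $n\geq2$, it satisfies
\begin{equation}\label{kappa formula}
\min\{\kappa_n(\lambda),\,n-2\}
=\min\{v_0(\Theta(\lambda))+\delta_n-n,\ n-2\}.
\end{equation}
\end{Lem}
\begin{proof}
Since steps are at most $1$, Lemma~\ref{conductor} shows that for $n\geq2$,
\begin{equation}\label{crude bound}
\delta_{n+1}\leq\delta_n+2,\qquad\delta_{n+2}\leq\delta_n+3.
\end{equation}
Put $\omega_m:=p^m\dlog u_{m,\lambda}=p^{2m}\dlog t_{m,\lambda}$. The
restriction of $\chi_{m,\lambda}$ to $G_{m+1}$ is $\chi_{m+1,\lambda}^{p^2}$,
so $w:=t_{m,\lambda}/t_{m+1,\lambda}^{p^2}$ is a unit in $\cO_{L_{m+1}}$. We
have $\omega_m-\omega_{m+1}=p^{2m}\dlog w$. For $m\geq n\geq2$, it follows
using \eqref{crude bound} that
\[
v_0(\omega_m-\omega_{m+1})\geq2m-\delta_{m+1}
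\geq2n-\delta_n-2+\frac{m-n}2.
\]
Hence the limit exists, and $v_0(\Theta(\lambda)-\omega_n)\geq2n-\delta_n-2$.
Since $\kappa_n(\lambda)=v_0(\omega_n)+\delta_n-n$, this gives
\eqref{kappa formula}.

A different choice of $t_{n,\lambda}$ changes $\omega_n$ by a form of
valuation at least $2n-\delta_n$, and so does not change the limit. It follows
that $\Theta$ is additive and equivariant for the coadjoint action. Taking
$n=2$ in \eqref{kappa formula} shows that $v_0\circ\Theta$ is bounded below.
Thus $\Theta$ is continuous, and hence $\ZZ_p$-linear.
\end{proof}

\begin{Lem}\label{Sen form injective}
The map $\Theta$ is injective.
\end{Lem}
\begin{proof}
The kernel of $\Theta$ is saturated and stable under $G$, so its annihilator
$\mathfrak h\subset\fg$ is an ideal with torsion-free quotient. By
\cite[Proposition~4.31]{DDMS99}, $G$ has a uniform quotient with Lie lattice
$\fg/\mathfrak h$. The map $\Theta$ for the corresponding subextension of
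$L_\infty$ is the restriction of the original one. We may thus assume that
$\Theta=0$ and derive a contradiction.

Put $\epsilon_n:=\delta_{n+1}-\delta_n>0$. Fix $n\geq3$ and put $k:=n-2$. By
Lemma~\ref{conductor} applied to $L_{n+1}/L_n$, there is a primitive $\lambda$
such that the steps $e_1,\dots,e_k$ of $L_n(u_{n,\lambda}^{1/p^k})/L_n$
satisfy $\epsilon_n\leq2e_1$. By \eqref{kappa formula} we have
$\kappa_n(\lambda)\geq k$, so Corollary~\ref{cyclic estimates}(a) yields
\[
\frac12\left(\frac32\right)^{k-1}\epsilon_n\leq e_k
\leq\min\left\{\frac1p,\ \epsilon_n+\dots+\epsilon_{n+k-1}\right\}.
\]
The first upper bound shows that $\epsilon_n\to0$. There are consequently
arbitrarily large $n$ such that $\epsilon_m\leq\epsilon_n$ for all $m\geq n$.
For such $n$, the second upper bound gives $(3/2)^{k-1}\leq2k$, which is
impossible for large $k$.
\end{proof}

\begin{Lem}\label{kappa bounded}
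There exists $a\geq0$ such that $\kappa_n(\lambda)\leq a$ for all primitive
$\lambda$ and all sufficiently large $n$.
\end{Lem}
\begin{proof}
The primitive elements of $\fg^*$ form a compact set, on which
$v_0\circ\Theta$ is bounded above and below by Lemmas~\ref{Sen form} and
\ref{Sen form injective}. By \eqref{kappa formula}, it thus suffices to bound
$\delta_n-n$ from above.

If $n\geq3$ and $\delta_n-n$ exceeds a suitable constant, then
\eqref{kappa formula} gives $\kappa_n(\lambda)\geq1$ for all $\lambda$. Every
character of $G_n/G_{n+1}$ then has step at most $1/p$ by
Lemma~\ref{degree p}(b), so $\delta_{n+1}-\delta_n\leq1$ by
Lemma~\ref{conductor}. In other words, $\delta_n-n$ cannot increase once it
exceeds that constant. By \eqref{crude bound} it never increases by more than
$1$ at a time, so it is bounded above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Sen theorem}]
With $a$ as in Lemma~\ref{kappa bounded}, fix an integer $k\geq2a+1$ and put
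$c:=p^{-dk-2}$. For $n$ large, put
\[
\Delta:=G_n/G_{n+k}\cong(\ZZ/p^k\ZZ)^d,
\qquad
\Delta':=\{g\in\Delta:i_{L_{n+k}}(g)\geq c\}.
\]
Then $\Delta'$ is a subgroup of $\Delta$. Let $\chi$ be a character of
$\Delta$ of order $p^k$, and let $K$ be the extension which it defines. By
Corollary~\ref{cyclic estimates}(b), the last step of $\chi$ exceeds $1/p$, so
an element $g\in\Gal(K/L_n)$ of order $p$ has $i_K(g)>p^{-2}$. By
Lemma~\ref{different}(c), some lift of $g$ belongs to $\Delta'$. Hence no
character of order $p^k$ is trivial on $\Delta'$. This means that
$\Delta/\Delta'$ is killed by $p^{k-1}$, so $\Delta'$ contains
$G_{n+k-1}/G_{n+k}$. This is the desired statement with $n+k-1$ in place of
$n$.
\end{proof}

\section{Rings of norms}
\label{sec:norms}

We can now state the main theorem. The rest of this section is devoted to its
proof.

\begin{Thm}\label{main theorem}
Let $\widetilde W\to W$ be a Lie tower over a smooth affinoid curve over $C$.
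The following conditions are equivalent.
\begin{enumerate}
\item[(a)] The diamond $\widetilde W$ is cohomologically smooth over $C$.
\item[(b)] The groups $H^0(\widetilde W,\FF_\ell)$ and
$H^1(\widetilde W,\FF_\ell)$ are finite.
\item[(c)] The diamond $\widetilde W$ is an affinoid perfectoid space over
$C$, and $\widetilde W^\flat\cong Y^{\perf}$ for some smooth affinoid curve
$Y$ over $C^\flat$.
\end{enumerate}
\end{Thm}

By Theorem~\ref{smoothness facts}, (c) implies (a) and (a) implies (b). In
proving that (b) implies (c), we may replace $G$ by an open subgroup $H$ and
$W$ by a connected component of $\widetilde W/H$. We first use this freedom to
reach the following situation.

\begin{Hyp}\label{good tower}
The group $G$ is uniform of dimension $d\geq1$; put $q:=p^d$. The curves
$W_n=\Spa A_n$ are connected, and the following hold.
\begin{enumerate}
\item[(i)] The integer $g(W_n)$ is independent of $n$.
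\item[(ii)] Each Shilov point of $W$ has a unique preimage in $W_n$, and the
resulting extension of fields is fierce.
\item[(iii)] There exists $\varpi\in C$ with $0<v(\varpi)\leq1$ such that
$G_n$ acts trivially on $A_{n+1}^\circ/\varpi$ for all $n\geq0$.
\end{enumerate}
\end{Hyp}

\begin{Lem}\label{reduction to good tower}
It suffices to prove condition (c) of Theorem~\ref{main theorem} under
Hypothesis~\ref{good tower}.
\end{Lem}
\begin{proof}
Assume (b). We may take $G$ to be uniform. The number of components of $W_n$
is bounded, so we may assume that every $W_n$ is connected. The maps
$\overline W_{n+1}\to\overline W_n$ are finite and surjective, so $s(W_n)$ is
nondecreasing. By Lemma~\ref{Betti number}, $2g(W_n)+s(W_n)$ is nondecreasing
and bounded. After moving up the tower, we may thus assume that $g(W_n)$ and
$s(W_n)$ are both constant. This gives (i).

It follows that $G$ fixes each point at infinity of $\overline W_n$, and so
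preserves each irreducible component. The preimage of a Shilov point $\eta$ of
$W$ is a $G$-orbit of Shilov points of $W_n$, so it is a single point. Let
$L_n$ be the completed residue field of this point; then
$\Gal(L_n/L_0)=G/G_n$.

Let $\Gamma_n$ be the image of $G$ in $\Aut(\overline L_n)$. It is a finite
$p$-group acting faithfully, with a fixed point, on a smooth projective curve
of genus at most $g(W)$. If that genus is positive, the order of $\Gamma_n$ is
bounded, because the moduli stack of pointed curves of a given positive genus
is a Deligne--Mumford stack of finite type. If the genus is $0$, then
$\Gamma_n$ consists of translations of the affine line. It is then killed by
$p$, so it has order at most $q$. Hence an open subgroup of $G$ acts trivially
on every $\overline L_n$. As there are finitely many $\eta$, moving up the
tower gives (ii).

Finally, apply Theorem~\ref{Sen theorem} at each $\eta$, and move up the tower
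once more. Since the spectral norm is computed at the Shilov points, this
gives (iii).
\end{proof}

For the remainder of \S\ref{sec:norms}, we assume
Hypothesis~\ref{good tower}. Put $R_n:=A_n^\circ/\varpi$. These are rings of
characteristic $p$, and the maps $R_n\to R_{n+1}$ are injective.

\begin{Lem}\label{Frobenius surjective}
The map $x\mapsto x^q$ carries $R_{n+1}$ onto $R_n$.
\end{Lem}
\begin{proof}
By (iii), for $x\in A_{n+1}^\circ$ we have
$x^q\equiv\Norm_{A_{n+1}/A_n}(x)\pmod\varpi$. The image $R'$ of the map is
therefore an $\cO_C$-subalgebra of $R_n$.

In particular, we have a finite extension of rings
$\overline A_{n+1}^{\,q}\subset\overline A_n$. By (ii), it induces an
isomorphism of total rings of fractions. The dimension of
$\overline A_n/\overline A_{n+1}^{\,q}$ is thus the difference between the
arithmetic genera of the two completed curves. The curve
$\Spec\overline A_{n+1}^{\,q}$ is a Frobenius twist of $\overline W_{n+1}$, so
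this difference is $g(W_{n+1})-g(W_n)$, which vanishes by (i).

Hence $R'$ surjects onto $\overline A_n$. Since $R_n$ is a finitely generated
$\cO_C$-algebra, there is a single $\pi\in C$ with $v(\pi)>0$ such that
$R_n=R'+\pi R_n$. As $\pi$ is nilpotent in $R_n$, we conclude that $R'=R_n$.
\end{proof}

\begin{Def}
Let $\widetilde A$ be the completion of $\varinjlim A_n$ for the spectral
norm, so that $\widetilde A^\circ/\varpi=\bigcup_nR_n$. By
Lemma~\ref{Frobenius surjective}, Frobenius is surjective on this ring. Hence
$\widetilde A$ is perfectoid, and $\widetilde W=\Spa\widetilde A$. We identify
$\widetilde A^{\flat\circ}$ with the ring of sequences $(x_n)_{n\geq0}$ in
$\widetilde A^\circ/\varpi$ satisfying $x_{n+1}^q=x_n$. The kernel of
$x\mapsto x_0$ is generated by an element $\varpi^\flat\in C^\flat$. The
\emph{ring of norms} is the subring $E:=E^+[1/\varpi^\flat]$ of
$\widetilde A^\flat$, where
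\[
E^+:=\{(x_n)\in\widetilde A^{\flat\circ}:x_n\in R_n\text{ for all }n\}.
\]
\end{Def}

\begin{Lem}\label{ring of norms}
The ring $E$ is a reduced affinoid $C^\flat$-algebra of pure dimension $1$
whose completed perfection is $\widetilde A^\flat$.
\end{Lem}
\begin{proof}
The ring $E^+$ is a closed $\cO_{C^\flat}$-subalgebra of
$\widetilde A^{\flat\circ}$. We first check that
\begin{equation}\label{saturated}
E^+\cap\varpi^\flat\widetilde A^{\flat\circ}=\varpi^\flat E^+.
\end{equation}
Suppose that $x=\varpi^\flat y$ with $x\in E^+$ and
$y\in\widetilde A^{\flat\circ}$. Then $x_{n+1}=\pi y_{n+1}$ for some
$\pi\in C$ with $v(\pi)=v(\varpi)/q^{n+1}$. Lift $x_{n+1}$ to $A_{n+1}^\circ$
and divide by $\pi$. The result is an element $y'\in A_{n+1}^\circ$ congruent
to $y_{n+1}$ modulo $\varpi/\pi$. Since $\varpi$ divides $(\varpi/\pi)^q$, the
element $y_n=y_{n+1}^q$ is the class of $(y')^q$, which lies in $R_n$. This
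proves \eqref{saturated}.

By Lemma~\ref{Frobenius surjective} and \eqref{saturated}, the map
$x\mapsto x_0$ induces an isomorphism $E^+/\varpi^\flat\cong R_0$. Thus $E^+$
is flat and topologically of finite type over $\cO_{C^\flat}$, with special
fiber $\overline W$. It follows that $E$ is affinoid of pure dimension $1$. By
\eqref{saturated} again, $E^+$ is the unit ball for the power-multiplicative
norm induced by $\widetilde A^\flat$, so $E$ is reduced and $E^\circ=E^+$.
Finally, the image of $(E^+)^{1/q^m}$ in $\widetilde A^\circ/\varpi$ is $R_m$,
so the perfection of $E^+$ is dense in $\widetilde A^{\flat\circ}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main theorem}]
By Lemmas~\ref{reduction to good tower} and \ref{ring of norms}, it remains to
replace $E$ by a smooth algebra with the same perfection. Let $E'$ be the
normalization of $E$; it is smooth because $C^\flat$ is algebraically closed.
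We claim that each classical point $x$ of $\Spa E$ has a unique preimage in
$\Spa E'$.

If not, then $V\setminus\{x\}$ is disconnected for every sufficiently small
connected affinoid neighborhood $V$ of $x$. View $V$ as a quasicompact open
subset of $\widetilde W$ and $x$ as a $C$-valued point. For all large $n$, $V$
is the preimage of a connected open subset $V_n\subset W_n$. Let $\Sigma$ be
the $G$-orbit of $x$. Its image in $W_n$ is a finite set of classical points,
whose removal does not disconnect the smooth curve $V_n$. Hence
$V\setminus\Sigma$ is connected. It is also dense in $V$, because
$\widetilde W\to W$ is open. Thus $V\setminus\{x\}$ is connected, which proves
the claim.

Let $I$ be the conductor of $E\subset E'$. By the claim, the finite
$C^\flat$-algebras $E/I\subset E'/I$ have the same reduced quotient. Hence
$(E')^{p^m}\subset E$ for some $m$, and we may take $Y:=\Spa E'$.
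\end{proof}

\begin{Eg}
Take $W=\Spa C\langle T^{\pm1}\rangle$ and
$A_n=C\langle T^{\pm1/p^n}\rangle$. Then $E$ is the ring
$C^\flat\langle(T^\flat)^{\pm1}\rangle$, where $T^\flat=(T^{1/p^n})_n$. This
is the familiar toric case.
\end{Eg}

\section{Uniqueness of deperfections}
\label{sec:uniqueness}

In order to glue the curves provided by Theorem~\ref{main theorem}, we must
know that they are intrinsic to the perfectoid space. The prototype for such a
statement is Kedlaya's theorem \cite{Ked18}: over a perfect field, every
continuous automorphism of the perfect power series ring in one variable is an
ordinary substitution composed with a power of Frobenius.

\begin{Lem}\label{injective series}
Suppose that $f\in C^\flat\langle z^{1/p^\infty}\rangle$ defines an injective
map $\cO_K\to K$ for every complete algebraically closed extension $K$ of
$C^\flat$. Then $f\in C^\flat\langle z^{1/p^m}\rangle$ for some $m$.
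\end{Lem}
\begin{proof}
Write
\[
f(z)=\sum_{\alpha\geq0}c_\alpha z^\alpha,
\qquad
f(z+h)-f(z)=\sum_{\beta>0}f_\beta(z)h^\beta,
\]
with $\alpha,\beta\in\ZZ[1/p]$. Choose $K$ and $z_0\in\cO_K$ representing the
Gauss point, so that $b_\beta:=f_\beta(z_0)$ is nonzero whenever $f_\beta$ is.
By hypothesis, the series $\sum b_\beta h^\beta$ has no zero with
$0<|h|\leq1$ in any extension of $K$.

For $0<r\leq1$, we claim that $|b_\beta|r^\beta$ attains its maximum at a
unique $\beta$. After enlarging $K$, we may write $r=|a|$ with $a\in K$. Then
$\sum b_\beta a^\beta h^\beta$ is a unit in
$K\langle h^{\pm1/p^\infty}\rangle$. After scaling, its reduction is a unit in
the perfection of a Laurent polynomial ring, and so is a monomial. This proves
the claim.

Since $b_\beta\to0$, the maximizing exponent is a locally constant function of
$r$, and hence equals some constant $\beta_0>0$. Letting $r\to0$, we find that
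$f_\beta=0$ for all $\beta<\beta_0$.

Now suppose that $\alpha>0$ and $c_\alpha\neq0$, and write $\alpha=Np^j$ with
$N$ an integer prime to $p$. The coefficient of $z^{\alpha-p^j}$ in $f_{p^j}$
is $Nc_\alpha\neq0$. Hence $p^j\geq\beta_0$, so the denominator of $\alpha$ is
bounded.
\end{proof}

\begin{Thm}\label{uniqueness}
Let $\cE$ and $\cE'$ be deperfections of a connected perfectoid space $Z$ over
$C^\flat$. Then $\cE'=\cE^{p^m}$ for a unique $m\in\ZZ$.
\end{Thm}
\begin{proof}
The integer $m$ is unique on any nonempty open subset, so the question is
local. Let $V'\subset Z$ be a connected affinoid for $\cE'$. Let $V\subset V'$
be a connected affinoid for $\cE$ with a map $z$ to the unit disc which is a
composite of rational embeddings and finite \'etale maps. Such subsets $V$
cover $Z$. The perfection of $V$ is pulled back from that of the disc, so
\begin{equation}\label{decomposition}
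\cO_Z(V)=\widehat{\bigoplus_{\alpha\in\ZZ[1/p]\cap[0,1)}}\cE(V)\,z^\alpha.
\end{equation}

Take a nonconstant $f\in\cE'(V')$. It is a $p^j$-th power of a function with
nonzero differential, so it is injective on a neighborhood of a general
classical point of $V$, even after extension of the base field. Choose a small
closed disc $D$ for $\cE$ within such a neighborhood. By
Lemma~\ref{injective series}, the restriction of $f$ to $D$ lies in
$\cE(D)^{1/p^k}$ for some $k\geq0$. The components of $f$ in
\eqref{decomposition} with $\alpha\notin p^{-k}\ZZ$ therefore vanish on $D$,
and hence on $V$. Thus $f\in\cE(V)^{1/p^k}$.

Apply this to a finite set of topological generators of $\cE'(V')$. We find
that $\cE'(V')\subset\cE(V)^{p^m}$ for some $m\in\ZZ$, which we may take to be
maximal. The resulting morphism of smooth curves
$(V,\cE^{p^m})\to(V',\cE')$ is injective, and it is generically \'etale by the
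maximality of $m$. It therefore has local degree $1$ everywhere and is an open
immersion. Hence $\cE'=\cE^{p^m}$ on $V$.
\end{proof}

\begin{Cor}
The automorphisms of the perfectoid disc $\Spa C\langle T^{1/p^\infty}\rangle$
over $C$ correspond under tilting to the substitutions $T\mapsto f(T^{p^m})$,
where $m\in\ZZ$ and $f$ is an automorphism of the closed unit disc over
$C^\flat$.
\end{Cor}

\begin{Cor}\label{group actions}
Let $Z$ be a connected perfectoid space over $C^\flat$, and let $\Gamma$ be a
group acting on $Z$ over $C^\flat$. If $\Gamma$ is perfect, or is a compact
$p$-adic Lie group, then it preserves every deperfection of $Z$.
\end{Cor}
\begin{proof}
By Theorem~\ref{uniqueness}, the deperfections form a $\ZZ$-torsor if there
are any, and $\Gamma$ acts on them through a homomorphism $\Gamma\to\ZZ$. This
is clearly trivial if $\Gamma$ is perfect. In the other case, it is trivial
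because $\Gamma$ has a subgroup of finite index in which every element is an
$\ell$-th power.
\end{proof}

\begin{Thm}\label{global theorem}
Let $X$ be a smooth curve over $C$ which is an increasing union of connected
affinoid open subsets $W^{(1)}\subset W^{(2)}\subset\cdots$. Let
$\widetilde X\to X$ be a Lie tower with group $G$. Then $\widetilde X$ is
cohomologically smooth if and only if it is a perfectoid space over $C$ whose
tilt admits a $G$-stable deperfection.
\end{Thm}
\begin{proof}
One direction is Theorem~\ref{smoothness facts}(b). Conversely, suppose that
$\widetilde X$ is cohomologically smooth. By Theorem~\ref{main theorem}, the
preimage of $W^{(j)}$ is perfectoid and its tilt $Z^{(j)}$ admits a
deperfection. The group $G$ permutes the finitely many components of $Z^{(j)}$
transitively. By Corollary~\ref{group actions}, a deperfection of one
component is preserved by its stabilizer, and so extends uniquely to a
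$G$-stable deperfection of $Z^{(j)}$. By Theorem~\ref{uniqueness}, the
$G$-stable deperfections of $Z^{(j)}$ thus form a $\ZZ$-torsor. The
restriction maps between these torsors are bijective, so we may choose a
compatible system of deperfections and glue.
\end{proof}

\section{The Lubin--Tate curve at infinite level}
\label{sec:Lubin-Tate}

We end by applying the preceding results to the space which motivated them.

\begin{Hyp}
Throughout \S\ref{sec:Lubin-Tate}, let $F\subset C$ be a finite extension of
$\QQ_p$. Let $D$ be the quaternion division algebra over $F$, and let $D^1$ be
its group of elements of reduced norm $1$.
\end{Hyp}

\begin{Def}
Fix a one-dimensional formal $\cO_F$-module of height $2$ over
$\overline\FF_p$. The generic fiber of its deformation space, extended to $C$,
is an open unit disc $\mathbb D$. Let $M$ be a connected component of the
Lubin--Tate space at infinite level over $\mathbb D$. By \cite{Str08}, the map
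$M\to\mathbb D$ is a Lie tower with group $\SL_2(\cO_F)$ whose finite layers
are connected. The action on $M$ extends to $\SL_2(F)\times D^1$; see
\cite{SW13, Wei16}.

Let $S\subset\mathbb D$ be the locus where the formal module has endomorphisms
not in $\cO_F$. It consists of classical points, namely the quasi-canonical
liftings of \cite{Gro86}, and it is closed \cite{IW20}. The \emph{non-special
locus} $M^{\ns}\subset M$ is the preimage of $\mathbb D\setminus S$.
\end{Def}

The following is a special case of the main theorem of \cite{IW20}.

\begin{Thm}[Ivanov--Weinstein]\label{IW}
The space $M^{\ns}$ is cohomologically smooth over $C$.
\end{Thm}

\begin{Thm}\label{Lubin-Tate theorem}
\begin{enumerate}
\item[(a)] There is a smooth connected curve $Y$ over $C^\flat$, unique up to
Frobenius twist, such that $(M^{\ns})^\flat\cong Y^{\perf}$.
\item[(b)] The action of $\SL_2(F)\times D^1$ on $(M^{\ns})^\flat$ is induced
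by an action on $Y$.
\item[(c)] The space $M^{\ns}$ is covered by open subsets which are \'etale
over $\Spa C\langle T^{1/p^\infty}\rangle$. Each $C$-valued point of $M^{\ns}$
has a basis of open neighborhoods isomorphic to
$\Spa C\langle T^{1/p^\infty}\rangle$.
\end{enumerate}
\end{Thm}
\begin{proof}
The intersection of $S$ with a closed disc in $\mathbb D$ is a compact set of
classical points, so it is covered by finitely many open discs of any given
radius. Removing smaller and smaller such discs from larger and larger closed
discs, we exhibit $\mathbb D\setminus S$ as an increasing union of connected
affinoids. By Theorems~\ref{global theorem} and \ref{IW}, the tilt of
$M^{\ns}$ admits a deperfection.

Classical points are endpoints of the Berkovich space of a smooth curve, so
removing the preimage of $S$ does not disconnect any finite layer of $M$.
Hence $M^{\ns}$ is connected. Now (a) follows from Theorem~\ref{uniqueness}.
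Part (b) follows from Corollary~\ref{group actions}, because $\SL_2(F)$ is
perfect and $D^1$ is compact.

The smooth curve $Y$ is locally \'etale over the closed unit disc, and each of
its classical points has a basis of neighborhoods which are closed discs.
Passing to perfections and untilting gives (c).
\end{proof}

\begin{Rmk}
The CM points cannot be included. For odd $p$, Weinstein \cite{Wei16} exhibits
infinitely many affinoids with reductions of positive genus accumulating at
each CM point. Condition (b) of Theorem~\ref{main theorem} therefore fails
over every affinoid neighborhood of a point of $S$.
\end{Rmk}

\begin{Rmk}
The theorem of Ivanov and Weinstein holds for all basic Rapoport--Zink spaces
of EL type, and one may ask whether Theorem~\ref{Lubin-Tate theorem}(c) does
as well, with polydiscs in place of discs. We do not know the answer.
Lemma~\ref{Frobenius surjective} relies on the genus. Moreover,
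Theorem~\ref{uniqueness} is false in dimension $2$: for any
$f\in\cO_{C^\flat}\langle x^{1/p^\infty}\rangle$, the substitution
$(x,y)\mapsto(x,y+f(x))$ is an automorphism of the perfectoid bidisc.
\end{Rmk}

\end{document}
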